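\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\al}{\alpha}
\newcommand{\eps}{\varepsilon}
\newcommand{\ka}{\kappa}
\newcommand{\pa}{\partial}
\newcommand{\tth}{\tilde\theta}
\newcommand{\PV}{\mathrm{PV}\!}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\dist}{dist}
\numberwithin{equation}{section}

\begin{document}

\title{Arbitrary stability shifting for global solutions of the Muskat problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the sets of times that a global analytic solution of the Muskat problem can spend in the Rayleigh--Taylor unstable regime before it flattens out. For periodic interfaces, and for asymptotically flat ones, they are exactly the finite unions of compact intervals. For bounded interfaces they are exactly the bounded countable unions of compact intervals. In particular, an interface can turn over and recover any number of times, at prescribed moments, and still exist for all time.
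\end{abstract}

\section{Introduction}

Two immiscible fluids of equal viscosity fill a homogeneous planar porous medium. The upper one has density $\rho^+$ and the lower one has density $\rho^->\rho^+$. In suitable units $\rho^--\rho^+=2$, and the velocity $v$, the pressure $p$ and the density $\rho$ obey
\[
v=-\nabla p-(0,\rho),\qquad \nabla\cdot v=0,\qquad \pa_t\rho+v\cdot\nabla\rho=0 .
\]
This is the Muskat problem \cite{Mus}. If the interface is written as $z(\al,t)=x(\al,t)+iy(\al,t)$, its motion is described by
\begin{equation}\label{contour}
z_t(\al)=\frac1\pi\,\PV\int_\RR\frac{x(\al)-x(\beta)}{|z(\al)-z(\beta)|^2}\,\big(z_\al(\al)-z_\al(\beta)\big)\,d\beta .
\end{equation}
The tangential part of \eqref{contour} only selects a parametrization. Since $\PV\int\pa_\beta\log|z(\al)-z(\beta)|\,d\beta=0$, the normal part is
\begin{equation}\label{normal}
x_\al y_t-y_\al x_t=-\frac1\pi\,\PV\int_\RR\pa_\al\log|z(\al)-z(\beta)|\;y_\al(\beta)\,d\beta .
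\end{equation}
The Rayleigh--Taylor function is $RT=2x_\al$. The interface is in the stable regime when $RT>0$ everywhere, and in the unstable regime otherwise. We call
\[
E=\{t\ge0:\ x_\al(\al,t)\le0\text{ for some }\al\}
\]
the \emph{unstable set} of the solution.

By a \emph{global analytic solution} we mean a family of curves, indexed by $t\ge0$, which near every time $t_0$ has a parametrization with the following properties. It solves \eqref{normal}, it satisfies $|z(\al)-z(\beta)|\ge c|\al-\beta|$, and $x-\al$ and $y$ extend to bounded holomorphic functions on $\{|\Im\al|<h,\ |t-t_0|<h\}$ for some $h>0$. The solution is \emph{periodic} if $z-\al$ is $2\pi$-periodic, and \emph{asymptotically flat} if $z-\al\to0$ as $|\al|\to\infty$. It \emph{relaxes} if for large $t$ it is the graph of a function $f(\cdot,t)$ with $\|f_x(\cdot,t)\|_{L^\infty}\to0$.

The problem is locally well posed in Sobolev spaces in the stable regime, and ill posed when the heavier fluid is on top \cite{CG}; see \cite{Zla} for interfaces that do not decay. Global existence is known under conditions on the slope \cite{CCGS,Cam} or on a critical Sobolev norm \cite{CL}. On the other hand, a stable interface can turn over \cite{CCFGL} and afterwards lose its smoothness \cite{CCFG}. Repeated changes of regime were found by C\'ordoba, G\'omez-Serrano and Zlato\v s. Writing S for stable and U for unstable, their results are as follows.

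\begin{theorem}[\cite{CGZ1,CGZ2}]\label{old}
On short time intervals, there is an asymptotically flat analytic solution with the pattern $\mathrm{U\to S\to U}$, and there are periodic analytic solutions with the patterns $\mathrm{S\to U\to S}$ and $\mathrm{U\to S\to U\to S\to U}$.
\end{theorem}

The periodic examples rely on a computer-assisted lemma. To our knowledge, four is the largest number of shifts obtained so far, and no solution of this problem was known to turn over and then exist globally.

We find all the patterns that a relaxing global analytic solution can follow. Theorems \ref{periodic}, \ref{line} and \ref{converse} together say that \emph{a set $E\subset[0,\infty)$ is the unstable set of such a solution if and only if it is a bounded countable union of compact intervals. The solution can be taken periodic, or asymptotically flat, if and only if $E$ is a finite union of compact intervals.} Single points count as intervals. No computer assistance is needed.

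The construction perturbs the explicit solution $\sinh y=Ce^{-t}\cos x$. Solutions of this type go back to Jacquard and S\'eguier \cite{JS}; see also \cite{How}. The main observation is that, in suitable coordinates, the linearization about it is the Poisson semigroup, however steep the interface is. As in \cite{CGZ1,CGZ2}, different vertical tangents are responsible for different shifts. We also use that the equation is essentially local away from the real axis, an idea familiar from work on vortex sheets and Hele-Shaw flow \cite{CO,SCH}.

Section \ref{SecExplicit} introduces the explicit solution and the equation for its perturbations. The periodic theorem is proved in Section \ref{SecMain} and transferred to the line in Section \ref{SecLine}. Section \ref{SecDisc} lists some remaining questions.

\section{An explicit solution and its perturbations}\label{SecExplicit}

Fix a small $\eps>0$ and set
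\[
K(t)=\operatorname{arsinh}(\eps^2e^t),\qquad \ka=\tanh K,\qquad \mu=\sech K,\qquad r=e^{-K},\qquad \omega^2=\ka^2+\mu^2\sin^2\theta .
\]
Then $\ka^2+\mu^2=1$, $K'=\ka$ and $\ka'=\mu^2\ka$. The function
\[
Z(\zeta,t)=\zeta+i\log(1+re^{i\zeta})-i\log(1-re^{-i\zeta})
\]
is holomorphic off the slits $2\pi\ZZ+i[K,\infty)$ and $\pi+2\pi\ZZ-i[K,\infty)$. A direct computation gives
\begin{equation}\label{Zid}
e^{iZ}=\frac{e^{i\zeta}-r}{1+re^{i\zeta}},\qquad Z_\zeta=\frac1{\ka+i\mu\sin\zeta},\qquad Z_t=-i\ka\mu\cos\zeta\;Z_\zeta .
\end{equation}
The image of the real axis is the curve $\sinh y=\eps^{-2}e^{-t}\cos x$. We look for solutions of the form
\begin{equation}\label{ansatz}
z(\theta,t)=Z\big(\theta+i\nu(\theta,t),t\big),
\end{equation}
where $\nu$ is real, analytic and $2\pi$-periodic, and its graph avoids the slits. By the first identity in \eqref{Zid}, these curves are embedded. Put
\begin{gather*}
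J(\theta,\nu,t)=|Z_\zeta(\theta+i\nu,t)|^2=\big(\omega^2-2\ka\mu\cos\theta\sinh\nu+\mu^2\sinh^2\nu\big)^{-1},\\
N=\int_0^\nu J(\theta,\nu',t)\,d\nu',\qquad M=\int_0^\nu J(\theta,\nu',t)\sinh\nu'\,d\nu' .
\end{gather*}
Let $H$ be the Hilbert transform on $\TT=\RR/2\pi\ZZ$, with $H\cos=\sin$, and let $\Lambda=\pa_\theta H$.

\begin{lemma}\label{equation}
The curve \eqref{ansatz} solves \eqref{normal} if and only if
\begin{equation}\label{Neq}
N_t+\ka\Lambda N=\pa_\theta G,\qquad G=\mu H(M\cos\theta)-\ka\mu M\sin\theta-R,
\end{equation}
where
\[
R(\theta)=\frac1{2\pi}\int_\TT\log\big(1+\varrho(\theta,\tth)^2\big)\,y_\theta(\tth)\,d\tth,\qquad
\varrho(\theta,\tth)=\frac{\sinh\frac12(\nu(\theta)-\nu(\tth))}{\sin\frac12(\theta-\tth)} .
\]
Moreover,
\begin{align}
y_\theta&=-\mu\omega^{-2}\sin\theta+\pa_\theta(\ka N-\mu M\cos\theta),\label{yeq}\\
x_\theta&=J\sigma,\qquad \sigma=\ka+\mu\big(\sin\theta\,\pa_\theta\sinh\nu-\cos\theta\sinh\nu\big).\label{sigma}
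\end{align}
In particular, $\nu=0$ is a solution.
\end{lemma}

\begin{proof}
Write $-i\ka\mu\cos(\theta+i\nu)=V_1+iV_2$, so that $V_1=-\ka\mu\sin\theta\sinh\nu$ and $V_2=-\ka\mu\cos\theta\cosh\nu$. The last identity in \eqref{Zid} gives $J_t=\pa_\theta(JV_1)+\pa_\nu(JV_2)$, for $J$ as a function of three variables. Hence the left side of \eqref{normal} is
\[
\Im(\bar z_\theta z_t)=J(\nu_t+V_2-\nu_\theta V_1)=N_t+\ka\mu\,\pa_\theta(M\sin\theta)-\ka\mu\omega^{-2}\cos\theta .
\]
After summing over periods, the right side is
\[
-\frac1\pi\,\pa_\theta\int_\TT\log\Big|\sin\frac{z(\theta)-z(\tth)}2\Big|\,y_\theta(\tth)\,d\tth .
\]
Let $\zeta(\theta)=\theta+i\nu(\theta)$. Since $e^{iZ}$ is a M\"obius function of $e^{i\zeta}$, replacing $z$ by $\zeta$ in the logarithm changes it by a function of $\theta$ plus a function of $\tth$. Neither contributes. As $|\sin\frac12(\zeta(\theta)-\zeta(\tth))|^2=(1+\varrho^2)\sin^2\frac12(\theta-\tth)$, the right side equals $-\Lambda y-\pa_\theta R$.

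Next, $\pa_\nu\Im Z=\Re Z_\zeta=J(\ka-\mu\cos\theta\sinh\nu)$. Therefore $y=Y+\ka N-\mu M\cos\theta$, where
\[
Y=\Im Z(\theta,t)=2\sum_{k\ge1\text{ odd}}\frac{r^k}k\cos k\theta,\qquad Y_\theta=-\frac{\mu\sin\theta}{\omega^2},\qquad \Lambda Y=\frac{\ka\mu\cos\theta}{\omega^2}.
\]
This proves \eqref{Neq} and \eqref{yeq}. Finally, \eqref{sigma} is the real part of $z_\theta=Z_\zeta(1+i\nu_\theta)$.
\end{proof}

The following picture guides the construction. For bounded $t$, the explicit solution consists of long, almost vertical walls joined by rounded tips, and $\sigma=\ka\approx\eps^2e^t$. A perturbation of size $\eps$ is nearly frozen by the linear part of \eqref{Neq}. At a point where it leaves the wall vertical, its quadratic interaction changes $\sigma$ to about $\eps^2(e^t+p+\lambda t)$. Suitable $p$ and $\lambda$ make this nonpositive exactly on a prescribed interval.

\section{Statement and proof of the main result}\label{SecMain}

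We will use the abstract Cauchy--Kowalevski theorem \cite{Nir,Nis} in the following form. Let $B_s$, $s_1\le s\le s_2$, be a decreasing scale of complex Banach spaces with nondecreasing norms. Suppose that, for all $s'<s$, the map $F(u,t)$ is holomorphic from $\{\|u\|_s<\delta,\ |t-t_0|<\delta\}$ to $B_{s'}$ and is bounded by $C_0/(s-s')$, with $C_0\ge1$. If $\|u_0\|_{s_2}<\delta/4$, then $u_t=F(u,t)$, $u(t_0)=u_0$ has a holomorphic solution with $\|u\|_{(s_1+s_2)/2}<\delta$ for $|t-t_0|<c/C_0$, where $c=c(\delta,s_2-s_1)$. It depends holomorphically on $u_0$, and it is locally unique, also among solutions defined only for real $t$.

For long times we need a variant of the iteration behind this theorem. In the next lemma, $\|\cdot\|_{s,t}$ ($s_0\le s\le4s_0$, $t\ge0$) are weighted supremum norms of holomorphic functions, nondecreasing in $s$.

\begin{lemma}\label{iteration}
Let $m\ge0$ satisfy $64\int_0^\infty m\le s_0$. Suppose that $\|\Phi(0)(t)\|_{4s_0,t}\le\delta/2$ for all $t$, and that
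\[
\|\Phi(u)(t)-\Phi(\tilde u)(t)\|_{s,t}\le\int_0^t\frac{m(t')\,\|u(t')-\tilde u(t')\|_{s(t'),t'}}{s(t')-s}\,dt'
\]
whenever $s(\cdot)>s$ is continuous and $\|u(t')\|_{s(t'),t'},\|\tilde u(t')\|_{s(t'),t'}\le\delta$ for $t'\le t$. Then the iterates of $\Phi$, starting from $0$, converge uniformly to a fixed point with $\|u(t)\|_{2s_0,t}\le\delta$ for all $t\ge0$.
\end{lemma}

\begin{proof}
Let $d_n(s,t)=(3+2^{-n})s_0-s-32\int_0^tm$ and $[w]_n=\sup_{d_n>0}d_n(s,t)\|w(t)\|_{s,t}$. If $u$ and $\tilde u$ have norms at most $\delta$ on $\{d_n>0\}$, the choice $s(t')=s+d_n(s,t')/2$ gives
\[
\|\Phi(u)(t)-\Phi(\tilde u)(t)\|_{s,t}\le4[u-\tilde u]_n\int_0^t\frac{m(t')\,dt'}{d_n(s,t')^2}\le\frac{[u-\tilde u]_n}{8\,d_n(s,t)} .
\]
Put $u_{-1}=0$ and $u_{n+1}=\Phi(u_n)$. Note that $[u_0]_0\le\frac32s_0\delta$ and $[w]_{n+1}\le[w]_n$. As long as each $u_k$, $k\le n$, has norm at most $\delta$ on $\{d_k>0\}$, we get $[u_{n+1}-u_n]_n\le\frac32s_0\delta\,8^{-n-1}$. On $\{d_{n+1}>0\}$ we have $d_n>2^{-n-1}s_0$, so there $\|u_{n+1}-u_n\|_{s,t}\le\frac32\delta\,4^{-n-1}$. These bounds add up to $\delta/2$, which closes the induction. Thus $u_n$ converges uniformly for $s\le\frac52s_0$, and the hypothesis with $s(t')=\frac52s_0$ shows that the limit is a fixed point.
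\end{proof}

For $t\ge0$ and complex $\theta$, let
\[
L=\log(1/\eps),\qquad \ell(\theta,t)=\ka(t)+|\sin\Re\theta|,\qquad D_s(t)=\{|\Im\theta|<s\,\ell(\theta,t)\}.
\]
For periodic holomorphic $f$, put $|f|_{s,t}=\sup_{D_s(t)}|f|$ and $\|f\|_{s,t}=\sup_{D_s(t)}\ell|f|$. Note that $\int_\TT\ell^{-1}d\theta\le CL$.

\begin{lemma}\label{estimates}
There are absolute constants $s_0,\delta_0,C>0$, with $s_0\le\frac1{100}$, such that the following hold for $s_0\le s'<s\le5s_0$ and $0\le t'\le t$.
\begin{enumerate}
\item[(a)] $\|\pa_\theta f\|_{s',t}\le C|f|_{s,t}/(s-s')$ and $|Hf|_{s,t}\le CL|f|_{s,t}$.
\item[(b)] The operator $S(t,t')=e^{-(K(t)-K(t'))\Lambda}$ satisfies
\[
\|\pa_\theta S(t,t')f\|_{s',t}\le CLe^{K(t')-K(t)}|f|_{s,t'}/(s-s').
\]
\item[(c)] If $\|N\|=\|N\|_{s,t}<\delta_0$, then $\nu$, $M$ and $G$ are holomorphic in $\theta\in D_s(t)$ and depend holomorphically on $N$. Both $\nu$ and $\sinh\nu$ equal $\omega^2N+O(\ka\|N\|^2+\ell\|N\|^3)$, and
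\[
M=\tfrac12\omega^2N^2+O(\|N\|^3),\qquad |G|_{s,t}\le CL\|N\|^2 .
\]
This remains true, with holomorphic dependence on time, if the coefficients $\ka,\mu,\omega$ are evaluated at a complex time within distance $s_0$ of $t$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The function $\ell$ is $1$-Lipschitz in $\theta$. So for $0\le s'<s$, the disc of radius $(s-s')\ell(\theta)/2$ about a point $\theta$ with $|\Im\theta|\le s'\ell(\theta)$ lies in $D_s$. This gives the first bound.

Now let $\theta\in D_s$ and $\tth\in\RR$, with $|\Re\theta-\tth|\le\pi$. If $|\theta-\tth|\le s_0\ell(\tth)/4$, Cauchy's estimate applies on a disc about $\tth$ of twice that radius. Otherwise $|\theta-\tth|\ge c(\ell(\theta)+\ell(\tth))$. In both cases
\begin{equation}\label{divided}
\Big|\frac{f(\theta)-f(\tth)}{\sin\frac12(\theta-\tth)}\Big|\le C\min\Big\{\frac{|f|_{s,t}}{\ell(\tth)},\ |f/\ell|_{s,t}\Big\}.
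\end{equation}
The formula $Hf(\theta)=\frac1{2\pi}\int_\TT(f(\tth)-f(\theta))\cot\frac12(\theta-\tth)\,d\tth$ extends $Hf$ holomorphically to $D_s$, and the second bound follows.

(b) We may assume that $f$ has mean zero. The function $f_+=\frac12(f+iHf)$ is holomorphic on $D_s(t')\cup\{\Im\theta>0\}$. By (a) and the Schwarz lemma, it is bounded there by $CLe^{-\Im\theta}|f|_{s,t'}$. The symmetric statement holds for $f_-=f-f_+$. With $\tau=K(t)-K(t')$ we have $S(t,t')f=f_+(\cdot+i\tau)+f_-(\cdot-i\tau)$. Since $\ka(t)-\ka(t')\le\tau$, the shifted domain $D_s(t)\pm i\tau$ lies in the domain of $f_\pm$. So $|S(t,t')f|_{s,t}\le CLe^{-\tau}|f|_{s,t'}$, and we apply (a).

(c) For real $\theta$ we have $\ell/2\le|\ka\pm i\mu\sin\theta|\le\ell$. Passing to $\theta\in D_{5s_0}$, or to the stated complex times, multiplies $\ka\pm i\mu\sin\theta$ by $1+O(s_0)$. So for small $s_0$ the root $\omega$ is holomorphic and $|\omega|$ is comparable to $\ell$. For $|\nu|\le c\ell$ this gives
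\[
\omega^2J=1+O\big(\ka|\nu|\ell^{-2}+|\nu|^2\ell^{-2}\big).
\]
Integrating in $\nu$ and inverting, we obtain $|\nu|\le C\ell\|N\|$ and the expansions of $\nu$, $\sinh\nu$ and $M$. By \eqref{divided}, $|\varrho(\theta,\tth)|\le C\|N\|$ for $\theta\in D_s$ and real $\tth$. By \eqref{yeq}, $|y_\theta|\le C/\ell$ on $\RR$. Hence $R$ is holomorphic and $|R|_{s,t}\le CL\|N\|^2$. The other terms of $G$ are covered by (a).
\end{proof}

We now choose the shape of the perturbation. For $\theta\in(0,\pi)$ we also use the variable $\xi\in\RR$ given by $\cos\theta=\tanh\xi$, so that $\sin\theta=\sech\xi$ and $\sin\theta\,\pa_\theta=-\pa_\xi$. For a polynomial $q$, write $q=q(\tanh\xi)$ and $\tilde q=q(\tanh\tilde\xi)$, and define
\begin{equation}\label{Gamma}
\Gamma_q=\frac1{4\pi}\int_\RR\Big[\frac{(q-\tilde q)^2}{\cosh(\xi-\tilde\xi)-1}+\frac{(q+\tilde q)^2}{\cosh(\xi-\tilde\xi)+1}\Big]d\tilde\xi,\qquad Q_q=\sech\xi\;\pa_\xi^2\Gamma_q .
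\end{equation}
Fix distinct points $\theta_1,\dots,\theta_n\in(0,\pi)$, with corresponding values $\xi_j$, and let $W(c)=\prod_j(c-\cos\theta_j)^2$.

\begin{lemma}\label{profile}
For every $\lambda^*\in\RR^n$ there are polynomials $q_\lambda$ of bounded degree, depending continuously on $\lambda$ in a closed cube centered at $\lambda^*$, such that $-q_\lambda'/W$ is a polynomial that is positive on $[-1,1]$, and $Q_{q_\lambda}(\theta_j)=\lambda_j$ for all $j$.
\end{lemma}

\begin{proof}
Given a polynomial $\Pi$, let $\chi$ be the polynomial with $\chi'=-W\Pi$ and $\chi(0)=0$. Let $k(\xi)=(1+\cosh\xi)^{-1}$, which has integral $2$. For $d>0$, viewing $\chi$ as a function of $\xi$, we have
\[
\Gamma_{d+\chi/d}=\pi^{-1}(2d^2+2\chi+k*\chi)+d^{-2}\Gamma_\chi .
\]
Since $\pa_\xi^2\chi(\xi_j)=0$, it follows that $Q_{d+\chi/d}(\theta_j)=\mathcal L_j\Pi+d^{-2}Q_\chi(\theta_j)$, where
\[
\mathcal L_j\Pi=-\frac{\sech\xi_j}\pi\int_\RR k'(\xi_j-\xi)\,(W\Pi)(\tanh\xi)\sech^2\xi\,d\xi .
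\]
We claim that $\mathcal L=(\mathcal L_j)_j$ maps the cone of polynomials positive on $[-1,1]$ onto $\RR^n$. If not, the image is a convex cone contained in a half-space. By the Weierstrass theorem, some nontrivial combination $\sum_jc_jk'(\xi_j-\xi)$ is then nonnegative for all $\xi$. Its integral is zero, so it vanishes identically. Taking Fourier transforms gives $c_j=0$ for all $j$, a contradiction.

Choose a positive $\Pi^*$ with $\mathcal L\Pi^*=\lambda^*$, and polynomials $\Pi_j$ such that $\mathcal L\Pi_j$ is the $j$-th basis vector. For $\gamma$ in a small ball, $\Pi=\Pi^*+\sum\gamma_j\Pi_j$ is positive. The vector $(Q_{d+\chi/d}(\theta_j))_j$ equals $\lambda^*+\gamma$ plus $d^{-2}$ times a fixed quadratic polynomial in $\gamma$. For large $d$, this map of $\gamma$ has a continuous inverse near $\lambda^*$.
\end{proof}

Fix also $p^*\in\RR^n$, and let $p$ range over a closed cube centered at $p^*$. Let $\hat q_p$ be a polynomial of bounded degree, linear in $p$, and put
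\[
A(\theta)=-q_\lambda'(\cos\theta)\sin^3\theta,\qquad P(\theta)=-\hat q_p'(\cos\theta)\sin^3\theta,\qquad Q=Q_{q_\lambda}.
\]
We choose $\hat q_p$ so that $P(\theta_j)=p_j$. On $(0,\pi)$, the function $A$ is positive except for nondegenerate double zeros at the $\theta_j$. Our initial condition is
\begin{equation}\label{data}
N_0=\Big[\frac{\eps\,(q_\lambda+\eps\hat q_p)(\cos\theta)}{\omega}-\frac{c_0\ka}{\omega^2}\Big]_{t=0},
\end{equation}
where the constant $c_0$ makes the mean zero. Since $\int_\TT\ka\omega^{-2}d\theta=2\pi$, we have $c_0=O(\eps L)$. From now on, $O^*(X)$ denotes a quantity bounded by $CL^CX$, with $C$ independent of $\eps,\theta,t,p,\lambda$.

\begin{lemma}\label{global}
For small $\eps$, the problem \eqref{Neq}, \eqref{data} has a real global solution, even in $\theta$ and continuous in $(p,\lambda)$, with
\begin{equation}\label{Nbound}
\|N(t)\|_{2s_0,t}=O^*(\eps e^{-K(t)}).
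\end{equation}
For each $t_0\ge0$ it extends holomorphically to $|t-t_0|<c/L$, with $\|N(t)\|_{s_0,t_0}<\delta_0$. The curves \eqref{ansatz} form a periodic global analytic solution that relaxes.
\end{lemma}

\begin{proof}
The function $N_0$ has a periodic primitive bounded by $C\eps L$ on $D_{5s_0}(0)$. With $u=e^KN$, Duhamel's formula reads $u=\Phi(u)$, where
\[
\Phi(u)(t)=e^{K(t)}\Big[S(t,0)N_0+\int_0^t\pa_\theta S(t,t')\,G\big(e^{-K(t')}u(t'),t'\big)\,dt'\Big].
\]
By Lemma \ref{estimates}(b), $\|\Phi(0)(t)\|_{4s_0,t}\le\delta/2$ with $\delta=C\eps L^2$. By (c) and Cauchy's estimate in $N$,
\[
|G(N)-G(\tilde N)|_{s,t}\le CL(\|N\|_{s,t}+\|\tilde N\|_{s,t})\|N-\tilde N\|_{s,t}
\]
for small $N,\tilde N$. So Lemma \ref{iteration} applies with $m=CL^2\delta e^{-K}$, whose integral is at most $CL^3\delta$. The iterates are real, even and continuous in the parameters, and so is their limit.

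For analyticity in time, apply the Cauchy--Kowalevski theorem to $N_t=\pa_\theta(G-\ka HN)$, with the norms $\|\cdot\|_{s,t_0}$, $s_0\le s\le\frac32s_0$. Since $\ka\le\ell$, Lemma \ref{estimates} allows $C_0=CL$. Finally, $\nu=O^*(\eps\ell e^{-K})$, so the graph of $\nu$ avoids the slits. As $t\to\infty$, both $\nu$ and $Z-\zeta$ tend to zero in a fixed strip, so the solution relaxes.
\end{proof}

\begin{lemma}\label{expansion}
Given $T>0$, there are $T_1\ge T$ and disjoint closed intervals $I_j\subset(0,\pi)$, centered at $\theta_j$ and with $A''\ge c>0$ on $I_j$, such that the following hold for small $\eps$. We have $\sigma>0$ on $[0,\pi]\times[0,\infty)$ outside $\bigcup_jI_j\times[0,T_1]$. Moreover, as $\eps\to0$,
\begin{equation}\label{C2}
\eps^{-2}\sigma=\eps^{-1}A(\theta)+e^t+P(\theta)+tQ(\theta)+o(1)\quad\text{in }C^2(I_j\times[0,T_1]),
\end{equation}
uniformly in $(p,\lambda)$.
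\end{lemma}

\begin{proof}
We work in $D_s$ with $s_0<s<2s_0$, and decrease $s$ slightly whenever we differentiate. Recall that $\ka\ge\eps^2/2$.

\emph{Step 1: positivity away from the points $\theta_j$.} By \eqref{sigma} and \eqref{Nbound}, $\sigma=\ka+O^*(\eps\ell)$. This is positive where $\ell\le\eps^{-1/2}\ka$. We may therefore assume that $\ka(t)\le2\eps^{1/2}$. Then $t\le2L$ and $\int_0^t\ka\le2\ka(t)$.

The function $N$ has mean zero, and its primitive is $O^*(\eps)$. So $\Lambda N=O^*(\eps\ell^{-2})$ by Lemma \ref{estimates}(a). Consider $\theta\in D_s(0)$ with $\sin\Re\theta\ge\ka(t)$. There $\ell(\theta,t')$ is comparable to $|\sin\theta|$ for all $t'\le t$. Integrating \eqref{Neq} in time and using \eqref{data}, we find
\begin{equation}\label{Nexp}
N=\frac{\eps\,(q_\lambda+\eps\hat q_p)(\cos\theta)}{\sin\theta}+\int_0^tG_\theta\,dt'+O^*(\eps\ka\ell^{-2}),\qquad \int_0^tG_\theta\,dt'=O^*(\eps^2\ell^{-1}).
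\end{equation}
Since $\omega^2=\sin^2\theta+O(\ka^2)$, Lemma \ref{estimates}(c) shows that $\nu$ and $\sinh\nu$ both equal
\begin{equation}\label{nuexp}
\eps\,(q_\lambda+\eps\hat q_p)(\cos\theta)\sin\theta+\sin^2\theta\int_0^tG_\theta\,dt'+O^*(\eps\ka).
\end{equation}
We insert this in \eqref{sigma}, applying Cauchy's estimate on discs of radius $c\sin\theta$. For real $\theta$ with $\sin\theta\ge2\ka$ the result is
\begin{equation}\label{sigexp}
\sigma=\ka+\eps A+\eps^2P+\sin^2\theta\,\pa_\theta\Big(\sin\theta\int_0^tG_\theta\,dt'\Big)+O^*(\eps\ka).
\end{equation}
In particular, $\sigma\ge\ka/2+\eps A+O^*(\eps^2\sin\theta)$. This is positive if $\ka\ge\eps^{3/2}$ or if $\sin\theta\le\eps^{1/4}$. It is also positive if $\sin\theta\ge\eps^{1/4}$ and $\theta\notin\bigcup I_j$, because then $\eps A\ge c\eps\sin^3\theta\ge c\eps^{3/2}\sin\theta$. It remains to treat $\theta\in I_j$ and $\ka(t)\le\eps^{3/2}$.

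\emph{Step 2: the quadratic term.} Assume $\ka(t)\le\eps^{3/2}$. Let $U$ be a small fixed disc centered at $\theta_j$, and take $I_j\subset U$. Let $U'\subset D_{s_0}(0)$ be the concentric disc of twice the radius. Put $g(\theta)=q_\lambda(\cos\theta)|\sin\theta|$, continued holomorphically to $U'$. On $\RR\cup U'$ we have
\[
\nu=\eps g+O^*(\eps^2),\qquad M=\tfrac12\eps^2q_\lambda(\cos\theta)^2+O^*(\eps^3+\eps^2\ka/\ell).
\]
Where $|\sin\Re\theta|\ge\ka$, this follows from \eqref{Nexp}, \eqref{nuexp} and evenness. Elsewhere it follows from \eqref{Nbound}. Since $\int_\TT\ka/\ell\le CL\ka$, we obtain on $U$
\[
\mu H(M\cos\theta)-\ka\mu M\sin\theta=\tfrac12\eps^2H\big(q_\lambda(\cos\theta)^2\cos\theta\big)+O^*(\eps^3).
\]
For $\theta\in U$ and $\tth\in\RR$, using Cauchy's estimate when $\tth$ is close to $U$, we also have
\[
\log(1+\varrho^2)=\eps^2F(\theta,\tth)+O^*(\eps^3),\qquad F(\theta,\tth)=\frac{(g(\theta)-g(\tth))^2}{4\sin^2\frac12(\theta-\tth)} .
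\]
By \eqref{yeq}, $y_\theta=-\mu\omega^{-2}\sin\theta+O^*(\eps/\ell)$, and the first term is odd. The function $F$ is Lipschitz in $\tth$, so $F(\theta,\tth)-F(\theta,-\tth)=O(|\sin\tth|)$. Also $\int_\TT|\mu\omega^{-2}\sin^2\theta-1|\,d\theta\le C\ka$. Hence $G=\eps^2\Gamma+O^*(\eps^3)$ on $U$, where
\[
\Gamma=\frac12H\big(q_\lambda(\cos\theta)^2\cos\theta\big)+\frac1{2\pi}\int_0^\pi\frac{F(\theta,\tth)-F(\theta,-\tth)}{\sin\tth}\,d\tth .
\]
To evaluate $\Gamma$, abbreviate $\cos\theta$, $\sin\theta$, $q_\lambda(\cos\theta)$ by $\mathsf c,\mathsf s,q$, with tildes for $\tth$. For even $f$ one has $Hf=\frac{\mathsf s}\pi\int_0^\pi\frac{\tilde f-f}{\tilde{\mathsf c}-\mathsf c}\,d\tth$. Also $F(\theta,\tth)-F(\theta,-\tth)=\mathsf s\tilde{\mathsf s}\,(q\mathsf s-\tilde q\tilde{\mathsf s})^2/(\mathsf c-\tilde{\mathsf c})^2$. Therefore
\[
\Gamma=\frac{\mathsf s}{2\pi}\int_0^\pi\frac{(q^2+\tilde q^2)(1-\mathsf c\tilde{\mathsf c})-2q\tilde q\,\mathsf s\tilde{\mathsf s}}{(\mathsf c-\tilde{\mathsf c})^2}\,d\tth
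=\frac1{2\pi}\int_\RR\frac{(q^2+\tilde q^2)\cosh(\xi-\tilde\xi)-2q\tilde q}{\sinh^2(\xi-\tilde\xi)}\,d\tilde\xi .
\]
This is $\Gamma_{q_\lambda}$ from \eqref{Gamma}.

\emph{Step 3: conclusion.} Since $\ka=\eps^2e^t+O(\ka^3)$, formula \eqref{sigexp} becomes
\[
\eps^{-2}\sigma=\eps^{-1}A+e^t+P+tQ+O^*(\eps^{1/2})\qquad(\theta\in I_j,\ \ka(t)\le\eps^{3/2}).
\]
Choose $T_1\ge T$ so that $e^t+P+tQ\ge1$ on $I_j$ for $t\ge T_1$ and all parameters. This proves the positivity statement. On $I_j\times[0,T_1]$ the error is $O^*(\eps^{1/2})$ in $C^0$. By the holomorphic bound in Lemma \ref{global}, it is $O^*(\eps^{-2})$ in $C^{12}$. Interpolation makes it $O^*(\eps^{1/12})$ in $C^2$.
\end{proof}

We can now prove the main result for periodic interfaces.

\begin{theorem}\label{periodic}
Let $0\le a_j\le b_j<\infty$ for $j=1,\dots,n$. There is a $2\pi$-periodic global analytic solution which relaxes and whose unstable set is $\bigcup_j[a_j,b_j]$. It fails to be a graph exactly for $t\in\bigcup_j(a_j,b_j)$.
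\end{theorem}

\begin{proof}
Choose $p_j^*,\lambda_j^*$ so that $e^t+p_j^*+\lambda_j^*t$ vanishes at $a_j$ and $b_j$, to second order if $a_j=b_j$. Apply the preceding lemmas with $T>\max b_j$. For $t\in[0,T_1]$ let
\[
m_j(t)=\min_{\theta\in I_j}\eps^{-2}\sigma(\theta,t).
\]
By \eqref{C2}, the function $B=\eps^{-2}\sigma-\eps^{-1}A$ is bounded in $C^2$. So the minimum is attained at a unique point $\theta_j+O(\eps)$. At that point $m_j=B+O(\eps)$, $m_j'=B_t$, and
\[
m_j''=B_{tt}-\frac{B_{t\theta}^2}{\eps^{-1}A''+B_{\theta\theta}}=B_{tt}+O(\eps).
\]
Thus $m_j=e^t+p_j+\lambda_jt+o(1)$ in $C^2[0,T_1]$. In particular, $m_j$ is strictly convex.

Let $u_j+w_jt$ be the affine function that agrees with $m_j$ at $a_j$ and $b_j$ (the tangent line if $a_j=b_j$). Then $(u,w)$ is continuous in $(p,\lambda)$ and equals $(p-p^*,\lambda-\lambda^*)+o(1)$. For small $\eps$, the map $(p,\lambda)\mapsto(p,\lambda)-(u,w)$ therefore sends the product of the two cubes into its interior. At a Brouwer fixed point we have $u=w=0$.

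By strict convexity, $m_j<0$ exactly on $(a_j,b_j)$ and $m_j\le0$ exactly on $[a_j,b_j]$. Lemma \ref{expansion}, evenness and \eqref{sigma} now identify the unstable set. If $x_\theta<0$ somewhere, the curve is not a graph. If $x_\theta\ge0$ everywhere, its zeros are isolated, so $x$ is strictly increasing and the curve is a graph.
\end{proof}

\section{Interfaces on the whole line}\label{SecLine}

Let $S_h=\{|\Im\al|<h\}$. For complex $\al$ we regard $z$ as the pair of holomorphic functions $(x,y)$, and we read $|z(\al)-z(\beta)|^2$ as a sum of two squares. The first lemma is a version, for curves that need not decay, of the analytic local theory in \cite{CCFGL}.

\begin{lemma}\label{local}
Let $\mathcal K$ be a set of real curves with $\|z-\al\|_{H^\infty(S_{h_0})}\le C_0$ and $|z(\al)-z(\beta)|\ge|\al-\beta|/C_0$ for real $\al,\beta$. There are $h\in(0,h_0/4)$ and $\delta,T_0>0$, depending only on $h_0$ and $C_0$, with the following property. For $z_0\in\mathcal K$ and $\|w\|_{H^\infty(S_{3h})}<\delta$, equation \eqref{contour} with datum $z_0+w$ has a unique solution for which $z-\al$ is holomorphic and uniformly bounded on $S_h\times\{|t|<2T_0\}$. It depends holomorphically on $w$. If such data converge locally uniformly, so do the solutions. If $x=\al$ initially, then $x=\al$ for all $t$.
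\end{lemma}

\begin{proof}
Let $z=z_0+w$ with $\|w\|_{H^\infty(S_s)}<4\delta$, where $h\le s'<s\le3h$. For $\al\in S_s$ and real $\beta$, put $\Delta=(z(\al)-z(\beta))/(\al-\beta)\in\mathbb C^2$. It lies within $C(h+\delta/h)$ of the corresponding real quotient for $z_0$ at $(\Re\al,\beta)$. So $|\Delta\cdot\Delta|\ge c$ if $h$ and $\delta/h$ are small. The right side of \eqref{contour} is
\[
\frac1\pi\,\PV\int_\RR\frac{\Delta_1}{\Delta\cdot\Delta}\,\frac{z_\al(\al)-z_\al(\beta)}{\al-\beta}\,d\beta .
\]
For $\al\in S_{s'}$, the integrand is bounded by $C/(s-s')$, by the argument used for \eqref{divided}. For large $|\al-\beta|$ we have $\Delta_1/(\Delta\cdot\Delta)=1+O(|\al-\beta|^{-1})$. Using oddness for the term with $z_\al(\al)$, and integrating by parts in the term with $z_\al(\beta)$, we see that the region $|\beta-\Re\al|>\rho\ge1$ contributes at most $C/(\rho(s-s'))$. So the Cauchy--Kowalevski theorem applies.

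The same tail bound lets us pass to bounded, locally uniform limits in the equation. The convergence statement then follows from Montel's theorem and uniqueness. The last statement holds because the first component of the right side vanishes when $x=\al$.
\end{proof}

The next two lemmas continue graphs for all time.

\begin{lemma}\label{small}
There is $\delta_1>0$ such that, for any $h>0$, every real $f_0$ with $\|f_0\|_{H^\infty(S_h)}\le\delta_1h$ is the initial datum of a global analytic solution that remains a graph and relaxes.
\end{lemma}

\begin{proof}
The equation is invariant under $z\mapsto\lambda z(\al/\lambda,t/\lambda)$, so we may take $h=4s_0$. For graphs, \eqref{normal} reads
\[
f_t+\Lambda f=\pa_x\mathcal G(f),\qquad \mathcal G(f)(x)=-\frac1{2\pi}\int_\RR\log(1+\Delta^2)f_x(\beta)\,d\beta,\qquad \Delta=\frac{f(x)-f(\beta)}{x-\beta},
\]
where now $\Lambda=(-\pa_x^2)^{1/2}$ on $\RR$. Let $\|f\|_{s,t}$ be the supremum of $|f|$ on $S_{s(1+t)}$. The Poisson kernel $\tau/(\pi(x^2+\tau^2))$ has uniformly bounded $L^1$ norm on each horizontal line with $|\Im x|\le\tau/2$. So $\|e^{-(t-t')\Lambda}f\|_{s,t}\le C\|f\|_{s,t'}$.

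For $x\in S_{s(1+t)}$ and real $\beta$, we have $|\Delta|\le C\|f\|_{s,t}/(1+t+|x-\beta|)$ and $|f_x(\beta)|\le C\|f\|_{s,t}/(1+t)$. Hence $\mathcal G$ is holomorphic for small $f$, and $\|\mathcal G(f)\|_{s,t}\le C\|f\|_{s,t}^3(1+t)^{-2}$. Lemma \ref{iteration} applies to Duhamel's formula with $\delta=C\delta_1$ and $m=C\delta^2(1+t)^{-3}$. The solution satisfies $|f_x|\le C/(1+t)$ on $\RR$, and it is analytic in time by Lemma \ref{local}.
\end{proof}

\begin{lemma}\label{persist}
Let $F(x,t)$, $t\ge0$, be a periodic graph solution that is bounded in $H^\infty(S_{h_0})$ and tends to $0$ as $t\to\infty$. Set $F(\cdot,\infty)=0$ and $\mathcal F_{t_1}=\{F(\cdot+c,t):c\in\RR,\ t_1\le t\le\infty\}$. Let $f_n$ be a bounded sequence of real functions in $H^\infty(S_{h_0})$. Suppose that every locally uniform limit of real translates of the $f_n$, along a subsequence, lies in $\mathcal F_0$. Then for large $n$, $f_n$ is the initial datum of a global analytic solution that remains a graph and relaxes.
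\end{lemma}

\begin{proof}
For $\Im x>0$, the equation for a graph is $f_t=\mathsf A(x,f,t)f_x+\mathsf B(x,f,t)$, where
\[
(\mathsf A,\mathsf B)(x,u,t)=\frac1\pi\,\PV\int_\RR\frac{(1,-f_x(\beta,t))}{1+\Delta^2}\,\frac{d\beta}{x-\beta},\qquad \Delta=\frac{u-f(\beta,t)}{x-\beta}.
\]
These coefficients involve $f$ only on the real axis. For $f\in\mathcal F_0$ and $u=f(x)$,
\[
\mathsf A=\frac{-i}{1+f_x(x)^2}+\frac1\pi\,\PV\int_\RR\Big(\frac1{1+\Delta^2}-\frac1{1+f_x(x)^2}\Big)\frac{d\beta}{x-\beta}.
\]
The last integral is holomorphic and bounded in a fixed strip, and it is real on $\RR$. So we can fix $h<h_0$ and $c>0$ such that $|\Im\Delta|\le\frac14$ and $-\Im\mathsf A\ge3c$ for all $f\in\mathcal F_0$ and $0<\Im x\le h$.

Say that a sequence has property $(\mathrm P_{t_1})$ if, apart from finitely many terms, it is bounded in $H^\infty(S_{h'})$ for some $h'>h$, and all its limits in the above sense lie in $\mathcal F_{t_1}$. We claim that there is $\tau>0$, depending only on $F$ and $h$, such that if $f_n$ has $(\mathrm P_{t_1})$ then $f_n(\cdot,\tau)$ has $(\mathrm P_{t_1+\tau})$.

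By Montel's theorem, for large $n$ the functions $f_n$ and $f_n'$ are bounded on $\overline{S_h}$ by a constant that depends only on $F$. Lemma \ref{local} gives solutions on $S_{h_1}\times[0,\tau]$, where $h_1<h$ and $\tau$ depend only on $F$ and $h$. Their limits at time $\tau$ lie in $\mathcal F_{t_1+\tau}$. It remains to recover the width of the strip.

By compactness and the tail bound in Lemma \ref{local}, for large $n$ we have $|\Im\Delta|\le\frac13$ and $-\Im\mathsf A\ge2c$ at $t=0$ on the set
\[
\{(x,f_n(x)):\ h_1/2\le\Im x\le h\}.
\]
Hence, on a fixed neighborhood of this set in $\mathbb C^2$ and for small $|t|$, the coefficients $\mathsf A,\mathsf B$ are holomorphic and bounded, and $-\Im\mathsf A\ge c$. Solve
\[
\dot X=-\mathsf A(X,U,t),\qquad \dot U=\mathsf B(X,U,t),\qquad (X,U)(0)=(x,f_n(x)),\qquad h_1/2\le\Im x\le h .
\]
After decreasing $\tau$ by an amount that depends only on $F$ and $h$, the solution exists on $[0,\tau]$. It satisfies $X-x=O(\tau)$, $\pa_xX=1+O(\tau)$ and $\Im X(\tau)\ge\Im x+c\tau$. So $x\mapsto X(\tau)$ is holomorphic and injective, and its image contains the strip $\{\frac34h_1<\Im X<h+c\tau\}$. If $\Im x\le\frac78h_1$, the trajectory stays in $S_{h_1}$, and there $U=f_n(X,t)$ by the equation. Thus $U\circ X^{-1}$ is a bounded holomorphic extension of $f_n(\cdot,\tau)$ up to height $h+c\tau$. Reflection in the real axis proves the claim.

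After $k$ steps we have $(\mathrm P_{k\tau})$. For a large fixed $k$ and all large $n$, this gives $\|f_n(\cdot,k\tau)\|_{H^\infty(S_h)}\le\delta_1h$. Lemma \ref{small} finishes the proof.
\end{proof}

Our building block comes from the proof of Theorem \ref{periodic} with $n=1$ and $a_1=b_1=0$. Fix $\eps$ and the parameters found there, and write $\al$ for $\theta$. Call the solution $z^0$, and let $z^\delta$ be the solution obtained when $p_1$ is increased by a small $\delta\ge0$. It has the following properties.
\begin{enumerate}
\item[(i)] The functions $z^\delta-\al$ are uniformly bounded and holomorphic on a set $\{|\Im\al|<h,\ \dist(t,[0,\infty))<h\}$. On a smaller set of this form, they tend to $0$ as $\Re t\to\infty$, and they converge uniformly to $z^0-\al$ as $\delta\to0$. We put $z^\delta(\al,\infty)=\al$.
\item[(ii)] There is $\al_1\in(0,\pi)$ such that $x_\al^0>0$ on $\RR\times[0,\infty)$ except on $\Sigma\times\{0\}$, where $\Sigma=\{\pm\al_1\}+2\pi\ZZ$. At these points $x^0_\al$ and its gradient in $(\al,t)$ vanish, and its Hessian is positive definite. Given $T_0>0$, we have $x_\al^\delta>0$ for $t\ge T_0$ if $\delta$ is small.
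\item[(iii)] The curve $z^\delta(\cdot,0)$ is holomorphic in $\delta$, and $\pa_\delta x_\al^\delta(\cdot,0)|_{\delta=0}$ equals a constant $b>0$ on $\Sigma$.
\end{enumerate}
Property (i) follows from Lemma \ref{global} and Vitali's theorem. Property (ii) follows from Lemma \ref{expansion} and from $m_1(0)=m_1'(0)=0<m_1''$. For (iii), note that $N_0$ is affine in $p_1$. Differentiating \eqref{data} gives $\pa_{p_1}\sinh\nu=\eps^2\hat q_1(\cos\theta)\sin\theta+O^*(\eps^3)$ on a disc about $\theta_1$. Hence $\pa_{p_1}\sigma=\eps^2(1+o(1))>0$ at $\al_1=\theta_1+O(\eps)$.

A periodic analytic solution is determined, as a family of curves, by its initial curve. Indeed, if it is written as a normal graph over that curve, then \eqref{normal} determines all its time derivatives. So Lemma \ref{local}, started from $z^\delta(\cdot,t_1)$, produces a reparametrization of $z^\delta(\cdot,t_1+t)$. Property (ii) is unaffected by such a reparametrization.

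\begin{theorem}\label{line}
Let $T<\infty$, and let $[a_j,b_j]\subset[0,T]$, $j\in\mathcal J\subset\mathbb N$, be a finite or countable family of compact intervals. There is a global analytic solution which relaxes and whose unstable set is $\bigcup_j[a_j,b_j]$. It fails to be a graph exactly for $t\in\bigcup_j(a_j,b_j)$. If $\mathcal J$ is finite, it can be taken asymptotically flat.
\end{theorem}

\begin{proof}
By scaling, it suffices to realize the intervals $[\eta a_j,\eta b_j]$ for some $\eta>0$. Let $\tau_R(\al)=(1+\al^2/R^2)^{1/2}-1$, with $\tau_\infty=0$. By (i), the curves $z^\delta(\al,\tau_R(\al))$, for small $\delta$ and large $R\le\infty$, and the curves $z^\delta(\cdot,t_1)$ satisfy the hypotheses of Lemma \ref{local} uniformly. Fix the resulting $T_0$. We write $X$ for the function $x_\al$ of a solution given by that lemma, and $X^0$ when the datum is $z^0(\cdot,0)$.

\emph{Step 1: the data.} Suppose that $x_\al=x_{\al\al}=0$ at a point $\al_0$. Differentiating \eqref{contour}, as in \cite{CCFGL,CGZ1}, gives
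\[
\pa_tx_\al(\al_0)=\frac2\pi\,y_\al(\al_0)\int_\RR\frac{[x]\,[y]\,x_\al(\beta)}{([x]^2+[y]^2)^2}\,d\beta,\qquad [f]=f(\al_0)-f(\beta).
\]
For $z^0(\cdot,0)$ and $\al_0\in\Sigma$, we have $y_\al(\al_0)\neq0$, and the integral vanishes by (ii). So the first variation of $\pa_tx_\al(\al_0)$, when $y$ is perturbed in the direction $\Phi$, is
\[
\mathcal M_{\al_0}\Phi=\frac2\pi\,y_\al(\al_0)\int_\RR\frac{[x]\,([x]^2-3[y]^2)\,x_\al(\beta)}{([x]^2+[y]^2)^3}\,[\Phi]\,d\beta .
\]
The kernel multiplying $[\Phi]$ is bounded and $O(|\beta|^{-3})$. It is continuous for $\beta\ne\al_0$, and it does not vanish identically. Hence some multiple $\phi$ of a narrow Gaussian satisfies $\mathcal M_{\al_1}\phi=1$. Let $\psi$ be the multiple of the entire function
\[
e^{-\al^2}(\cos\al-\cos\al_1)^2/(\al-\al_1)
\]
with $\psi'(\al_1)=1$. Then $\psi'=0$ on the rest of $\Sigma$.

Let $\mathfrak q_{\al_0}(u,\tau)$ be the quadratic Taylor polynomial of $X^0$ at $(\al_0,0)$. It is positive definite, so $\min_u\mathfrak q_{\al_1}(u,\tau)=c_1\tau^2$ with $c_1>0$. Put $\gamma_j^*=-c_1(a_j+b_j)$ and $\pi_j^*=c_1a_jb_j$. For parameters in the box $|\gamma_j-\gamma_j^*|\le1$, $|\pi_j-\pi_j^*|\le1$, set
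\[
\Phi(\al)=\sum_j\gamma_j\,\phi(\al-2\pi n_0j),\qquad \Psi(\al)=\sum_j(\pi_j-\bar p)\,\psi(\al-2\pi n_0j),\qquad \al^j=\al_1+2\pi n_0j .
\]
Since the kernel is integrable, we can choose the integer $n_0$ so large that $|\mathcal M_{\al^j}\Phi-\gamma_j|\le\frac12$ throughout the box. We then choose $\bar p\ge1$ so large that
\[
\mathfrak q_{\al_0}(u,\tau)+\tau\mathcal M_{\al_0}\Phi+\bar p\ge1
\]
for all $u,\tau$, all $\al_0\in\Sigma$ and all parameters. The initial curve is
\begin{equation}\label{linedata}
z^\delta\big(\al,\tau_R(\al)\big)+\eta^2\Psi(\al)+i\eta\,\Phi(\al),\qquad \delta=\bar p\,\eta^2/b .
\end{equation}

\emph{Step 2: the interval $[0,T_0]$ when $R=\infty$.} The solution is holomorphic in $\eta$, and the term of order $\eta$ in \eqref{linedata} does not change $x$. Therefore
\[
X=X^0+\eta\,t\,Y_1(\al,t)+\eta^2Y_2(\al,t,\eta),
\]
with $Y_1,Y_2$ holomorphic and uniformly bounded. For $\al_0\in\Sigma$ we have $Y_1(\al_0,0)=\mathcal M_{\al_0}\Phi$ and, by (iii), $Y_2(\al_0,0,0)=\bar p+\Psi'(\al_0)$. By (ii), $X^0\ge c\min\{1,\dist(\al,\Sigma)^2+t^2\}$ on $\RR\times[0,T_0]$. So for small $\eta$ we have $X>0$ outside the rectangles
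\[
|\al-\al_0|\le C_1\eta,\qquad 0\le t\le C_2\eta\qquad(\al_0\in\Sigma),
\]
where we take $C_2\ge T$ large and $C_1$ much larger than $C_2$. In these rectangles,
\[
\eta^{-2}X(\al_0+\eta u,\eta\tau)=\mathfrak q_{\al_0}(u,\tau)+\tau\mathcal M_{\al_0}\Phi+\bar p+\Psi'(\al_0)+O(\eta)\quad\text{in }C^2,
\]
uniformly in $\al_0$ and the parameters. If $\al_0$ is none of the $\al^j$, then $\Psi'(\al_0)=0$ and this is positive. For $\al_0=\al^j$, its minimum over $|u|\le C_1$ is
\[
m_j(\tau)=c_1\tau^2+\tau\mathcal M_{\al^j}\Phi+\pi_j+O(\eta)\quad\text{in }C^2[0,C_2].
\]
Thus $m_j$ is strictly convex. Its affine interpolant $u_j+w_j\tau$ at $a_j,b_j$ satisfies
\[
|u_j-(\pi_j-\pi_j^*)|\le C\eta,\qquad |w_j-(\gamma_j-\gamma_j^*)|\le\tfrac12+C\eta .
\]
So $(\pi,\gamma)\mapsto(\pi-u,\gamma-w)$ maps the box into itself. By Lemma \ref{local}, it is continuous in the product topology. The Schauder--Tychonoff theorem gives parameters with $u=w=0$. As in Theorem \ref{periodic}, the solution then has the required pattern on $[0,T_0]$.

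The same expansion with $\Phi=\Psi=0$, together with (ii), shows that $z^\delta$ is stable for all $t\ge0$.

\emph{Step 3: asymptotically flat data.} Let $\mathcal J$ be finite and fix a small $\eta$. For $R<\infty$, the curve \eqref{linedata} is asymptotically flat by (i). Suppose that $R\to\infty$ and $|k|\to\infty$, with $k\in\ZZ$. The translates of \eqref{linedata} by $2\pi k$ then converge locally, along a subsequence, to $z^\delta(\cdot,t_1)$ for some $t_1\in[0,\infty]$. These limits stay stable. By Lemma \ref{local} there is therefore $\rho$ such that $X>0$ for $|\al|\ge\rho$, $t\in[0,T_0]$, all large $R$ and all parameters.

On bounded sets of $\al$, the function $X$ converges in $C^2$, as $R\to\infty$, to the function of Step 2, uniformly in the parameters. So the positivity, the convexity and the fixed point argument of that step remain valid for large $R$.

\emph{Step 4: later times.} Take $\eta_n\to0$. Take $R_n=\infty$ or, in the asymptotically flat case, $R_n\to\infty$ large enough for Step 3. Use the parameters found above. By (i), every local limit of $2\pi\ZZ$-translates of these data is $z^0(\cdot,t_1)$ for some $t_1\in[0,\infty]$. At time $T_0$, every local limit of the solutions thus parametrizes the stable curve $z^0(\cdot,t_1+T_0)$. It follows that $X(\cdot,T_0)\ge c>0$ for large $n$. The curves at time $T_0$ are therefore graphs of functions $f_n$ that are bounded and holomorphic in a fixed strip.

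Lemma \ref{persist} applies, with $F(\cdot,t)$ the function whose graph is $z^0(\cdot,T_0+t)$. So for large $n$ the solution is global, is stable for $t\ge T_0$, and relaxes. Asymptotic flatness persists in time by Lemma \ref{local}, applied to translates that tend to infinity.
\end{proof}

No other sets can occur.

\begin{theorem}\label{converse}
The unstable set of a global analytic solution that relaxes is a bounded countable union of compact intervals. If the solution is periodic or asymptotically flat, it is a finite union of compact intervals.
\end{theorem}

\begin{proof}
The set $E$ is bounded because the solution relaxes. Cover it by finitely many compact intervals $I$, each carrying one analytic parametrization. For $k\in\mathbb N$, the set $\{(\al,t)\in[-k,k]\times I:\ x_\al\le0\}$ is compact and semianalytic. It therefore has finitely many connected components \cite{BM}, and each of them projects onto a compact interval of times. Taking the union over $k$ proves the first claim.

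In the periodic case, one value of $k$ suffices. The same is true in the asymptotically flat case, because then Vitali's theorem gives $x_\al\to1$ as $|\al|\to\infty$, uniformly on $I$.
\end{proof}

\section{Further discussion}\label{SecDisc}

Every open subset of $\RR$ is a countable union of open intervals. So by Theorem \ref{line}, any bounded open subset of $(0,\infty)$ is exactly the set of times at which some global analytic solution fails to be a graph. The complement of the Cantor set in $[0,1]$ is an example. Two questions are left open.

\begin{rem}
Theorem \ref{converse} uses analyticity. We do not know whether a periodic solution that is only $C^\infty$ can shift infinitely often in bounded time. The results of Shi \cite{Shi}, on the analyticity of smooth solutions away from their turnover points, suggest that such an example would be delicate.
\end{rem}

\begin{rem}
Our interfaces are very steep, since the explicit solution has initial slope $\eps^{-2}$. They give no information on the smallest initial slope that can lead to turning, which is the subject of a conjecture in \cite{CGZ1}.
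\end{rem}

\begin{thebibliography}{99}\small

\bibitem{BM} E. Bierstone and P. D. Milman. Semianalytic and subanalytic sets. \emph{Publ. Math. IH\'ES} 67 (1988), 5--42.

\bibitem{CO} R. E. Caflisch and O. F. Orellana. Long time existence for a slightly perturbed vortex sheet. \emph{Comm. Pure Appl. Math.} 39 (1986), 807--838.

\bibitem{Cam} S. Cameron. Global well-posedness for the two-dimensional Muskat problem with slope less than 1. \emph{Anal. PDE} 12 (2019), 997--1022.

\bibitem{CCFG} A. Castro, D. C\'ordoba, C. Fefferman and F. Gancedo. Breakdown of smoothness for the Muskat problem. \emph{Arch. Ration. Mech. Anal.} 208 (2013), 805--909.

\bibitem{CCFGL} A. Castro, D. C\'ordoba, C. Fefferman, F. Gancedo and M. L\'opez-Fern\'andez. Rayleigh--Taylor breakdown for the Muskat problem with applications to water waves. \emph{Ann. of Math.} 175 (2012), 909--948.

\bibitem{CCGS} P. Constantin, D. C\'ordoba, F. Gancedo and R. M. Strain. On the global existence for the Muskat problem. \emph{J. Eur. Math. Soc.} 15 (2013), 201--227.

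\bibitem{CG} D. C\'ordoba and F. Gancedo. Contour dynamics of incompressible 3-D fluids in a porous medium with different densities. \emph{Comm. Math. Phys.} 273 (2007), 445--471.

\bibitem{CGZ1} D. C\'ordoba, J. G\'omez-Serrano and A. Zlato\v s. A note on stability shifting for the Muskat problem. \emph{Philos. Trans. Roy. Soc. A} 373 (2015), 20140278.

\bibitem{CGZ2} D. C\'ordoba, J. G\'omez-Serrano and A. Zlato\v s. A note on stability shifting for the Muskat problem, II: From stable to unstable and back to stable. \emph{Anal. PDE} 10 (2017), 367--378.

\bibitem{CL} D. C\'ordoba and O. Lazar. Global well-posedness for the 2D stable Muskat problem in $H^{3/2}$. arXiv:1803.07528.

\bibitem{How} S. D. Howison. A note on the two-phase Hele-Shaw problem. \emph{J. Fluid Mech.} 409 (2000), 243--249.

\bibitem{JS} P. Jacquard and P. S\'eguier. Mouvement de deux fluides en contact dans un milieu poreux. \emph{J. M\'ecanique} 1 (1962), 367--394.

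\bibitem{Mus} M. Muskat. Two fluid systems in porous media. The encroachment of water into an oil sand. \emph{Physics} 5 (1934), 250--264.

\bibitem{Nir} L. Nirenberg. An abstract form of the nonlinear Cauchy--Kowalewski theorem. \emph{J. Differential Geom.} 6 (1972), 561--576.

\bibitem{Nis} T. Nishida. A note on a theorem of Nirenberg. \emph{J. Differential Geom.} 12 (1977), 629--633.

\bibitem{Shi} J. Shi. Regularity of solutions to the Muskat equation. arXiv:2211.11006; see also arXiv:2310.14531.

\bibitem{SCH} M. Siegel, R. E. Caflisch and S. Howison. Global existence, singular solutions, and ill-posedness for the Muskat problem. \emph{Comm. Pure Appl. Math.} 57 (2004), 1374--1411.

\bibitem{Zla} A. Zlato\v s. The 2D Muskat problem I: Local regularity on the half-plane, plane, and strips. arXiv:2401.14659.

\end{thebibliography}

\end{document}
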